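\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\ba}{\bm\alpha}
\newcommand{\bb}{\bm\beta}
\newcommand{\bl}{\bm\lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\law}{\overset{(d)}{=}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Point-to-line polymers and orthogonal ensembles]{Point-to-line polymers, the flat KPZ equation\\ and orthogonal ensembles}
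\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the point-to-line partition function of the log-gamma polymer, of any length and with arbitrary inhomogeneity parameters, has the law of an alternating sum of exponentials over an explicit point process of orthogonal type. This leads to a Fredholm Pfaffian for its Laplace transform. In the weak noise limit we obtain the exact one-point law of the KPZ equation with flat initial data: at time $t$ the exponential of the height is distributed as $2e^{-t/24}\sum_{i\ge1}(-1)^{i-1}e^{t^{1/3}\fa_i/2}$, where $\fa_1>\fa_2>\cdots$ is the GOE Airy point process. We also give a necessary and sufficient condition on the parameters for GOE Tracy--Widom fluctuations of the polymer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Several positive temperature models in the Kardar--Parisi--Zhang class are now known to be tied, by exact identities, to the point processes of random matrix theory. The prototype is the stochastic heat equation
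\begin{equation}\label{SHE}
\partial_t\cZ=\tfrac12\partial_x^2\cZ+\dot W\cZ ,
\end{equation}
with $\dot W$ space-time white noise, whose logarithm solves the KPZ equation. For delta initial data, the formula of \cite{ACQ} for its one-point law can be recast in terms of the GUE Airy point process \cite{BG,GS}. A similar statement holds on the half-line \cite{BBCW,Par,GS}. For flat initial data, $\cZ(0,\cdot)\equiv1$, Calabrese and Le Doussal \cite{CLD,LDC} predicted a Fredholm Pfaffian by the replica method. To our knowledge, no exact formula for this law has been proved.

In this article we obtain one, by way of the log-gamma polymer of Sepp\"al\"ainen \cite{Sep}. Fix $N\ge1$ and $\ba\in\R_+^N$, where $\R_+=(0,\infty)$. Take independent weights
\begin{equation}\label{weights}
W_{i,j}^{-1}\sim\mathrm{Gamma}(\alpha_i+\alpha_{N+1-j},1),\qquad i,j\geq 1,\quad i+j\le N+1 .
\end{equation}
The \emph{point-to-line partition function} is
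\[
Z_N:=\sum_\pi\prod_{(i,j)\in\pi}W_{i,j},
\]
where $\pi$ runs over the directed nearest neighbor paths from $(1,1)$ to the line $i+j=N+1$.

For even $N$, Bisi and Zygouras \cite{BZ} expressed $\E[e^{-rZ_N}]$ as an integral of two orthogonal Whittaker functions, and then as an $N$-fold contour integral. (Their $(\ba,\bb,0)$-log-gamma measure is \eqref{weights} with parameters $(\alpha_1,\dots,\alpha_n,\beta_n,\dots,\beta_1)$.) Their contour integrals contain the cross terms $1/\Gamma(\lambda_i+\lambda_j)$. These obstruct the method that turns the point-to-point formula of \cite{COSZ} into a Fredholm determinant \cite{BCR}, and the asymptotic analysis was left open in \cite{BZ}.

Our main result, Theorem \ref{thm:main}, identifies the random variable behind these integrals. We construct a point process $x_1>x_2>\cdots$ with explicit Pfaffian structure, determined by the function
\begin{equation}\label{G}
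G_{\ba}(z):=\prod_{j=1}^N\frac{\Gamma(\alpha_j-z/2)}{\Gamma(\alpha_j+z/2)},
\end{equation}
and prove that, for every $N$ and every $\ba$,
\begin{equation}\label{main}
Z_N\law e^{x_1}-e^{x_2}+e^{x_3}-e^{x_4}+\cdots .
\end{equation}
This identity has three consequences.
\begin{itemize}
\item[(i)] For $N\ge3$, the Laplace transform of $Z_N$ is a Fredholm Pfaffian (Theorem \ref{thm:pf}).
\item[(ii)] For every $t>0$, the solution of \eqref{SHE} with flat initial data satisfies
\begin{equation}\label{kpz}
\cZ(t,0)\law 2e^{-t/24}\sum_{i\ge1}(-1)^{i-1}e^{t^{1/3}\fa_i/2},
\end{equation}
where $\fa_1>\fa_2>\cdots$ is the GOE Airy point process, that is, the edge limit of the GOE. Its Laplace transform is again a Fredholm Pfaffian (Theorem \ref{thm:kpz}).
\item[(iii)] Let $\ba$ depend arbitrarily on $N$ and, with $\psi=\Gamma'/\Gamma$, set
\begin{equation}\label{mk}
m:=-\sum_{j=1}^N\psi(\alpha_j),\qquad \kappa:=\Big(-\frac18\sum_{j=1}^N\psi''(\alpha_j)\Big)^{1/3}.
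\end{equation}
If $\kappa\to\infty$, then $(\log Z_N-m)/\kappa$ converges to the GOE Tracy--Widom law if and only if $\kappa\min_j\alpha_j\to\infty$ (Theorem \ref{thm:goe}).
\end{itemize}

The proof of \eqref{main} starts from the ensemble with density proportional to $\det(e^{-p_jx_i})$. This is the exponential version of the measure that Baik and Rains \cite{BR} attached to point-to-line last passage percolation. We show that the Laplace transform of an alternating sum over this ensemble is a contour integral with precisely the cross terms of \cite{BZ}, because both solve the same first order differential recursion. When the $p_j$ form $N$ arithmetic progressions, the integral collapses to $N$ variables. As the progressions become infinite, it converges to the Laplace transform of $Z_N$.

Let us place this among earlier work. Matching a positive temperature model with a zero temperature one whose parameters form progressions is in the spirit of Borodin's identity for the stochastic six-vertex model \cite{Bor}. Other free fermionic descriptions of point-to-point polymers, in the full or half space, appear in \cite{IMS,CC}. The closest analogues of \eqref{kpz} are due to Gorin and Sodin \cite{GS}, who wrote the droplet solutions as sums of exponentials of Airy points with independent $\chi^2$ coefficients. In \eqref{kpz} the coefficients are instead deterministic signs. At zero temperature, the relation between flat growth and the whole GOE edge process is due to Ferrari \cite{Fer}.

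On the flat problem itself, Ortmann, Quastel and Remenik \cite{OQR} found a Fredholm Pfaffian for ASEP, but for a transform that does not determine the law. Grange \cite{Gra} treated $Z_N$ by the replica method. FitzGerald and Warren \cite{FW} related $Z_N$ to a Brownian polymer. Barraquand and Wang \cite{BW} solved the half-space geometry of \cite{BZ} by matching it with a point-to-point polymer, and our use of auxiliary columns to improve convergence is similar to theirs. The GOE limit of the flat KPZ equation as $t\to\infty$ is known \cite{QS,Vir}. So is the convergence of the homogeneous log-gamma polymer to the directed landscape \cite{Zha}. What is new in (iii) is therefore the range of parameters and the sharp criterion.

We do not obtain an analogue of \eqref{main} for the point-to-half-line polymer, or in the presence of the auxiliary parameter $\gamma>0$ of \cite{BZ}. Our Pfaffian for the KPZ equation is written differently from that of \cite{CLD}, and we compare the two only in part (Remark \ref{rem:CLD}).

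\medskip
{\bf Organization of the article.} Section \ref{sec:ens} introduces the point processes and their limits. In Section \ref{sec:laplace} we prove \eqref{main} and derive the Fredholm Pfaffian. Section \ref{sec:limits} treats the KPZ and Tracy--Widom limits. Appendix \ref{app} contains the estimates on Gamma functions.

\section{Orthogonal ensembles}\label{sec:ens}

A \emph{configuration} is a sequence $x_1\ge x_2\ge\cdots$ in $[-\infty,\infty)$ that tends to $-\infty$. Finite configurations are padded with $-\infty$. A configuration is \emph{simple} if its finite points are distinct. Convergence in law of random configurations means joint convergence of the first $k$ points, for every $k$.

For a continuous non-decreasing function $\phi$ on $[-\infty,\infty)$ with $\phi(-\infty)=0$, we set
\[
S_\phi:=\sum_{i\ge1}(-1)^{i-1}\phi(x_i).
\]
The remainder after $k$ terms is at most $\phi(x_{k+1})$ in modulus. Therefore, if configurations converge in law and $\phi_n\to\phi$ uniformly on each $[-\infty,L]$, then $S_{\phi_n}$ converges in law to $S_\phi$.

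We describe configurations through their \emph{parity}
\[
\sigma(u):=(-1)^{\#\{i\colon x_i>u\}} .
\]
Such spin variables were used for annihilating particles by Tribe and Zaboronski \cite{TZ}. For an antisymmetric $k\times k$ matrix $M$ and $v\in\R^k$, we write $\Pf(M;v)$ for $\Pf M$ if $k$ is even, and for $\Pf\big(\begin{smallmatrix}M&v\\-v^\top&0\end{smallmatrix}\big)$ if $k$ is odd. Throughout, $\iota=\sqrt{-1}$.

\begin{definition}
Let $\ell\ge-\infty$, and let $A\in C^1(\ell,\infty)$ be such that $A$ and $A'$ decay exponentially at $+\infty$. Put $B(u):=\int_u^\infty A$. Let $Q$ be the antisymmetric kernel given for $u>v$ by
\[
Q(u,v):=1+B(u)-B(v)-\int_0^\infty\big[A(u+s)B(v+s)-B(u+s)A(v+s)\big]\dd s .
\]
A simple random configuration is \emph{governed by $A$} on $(\ell,\infty)$ if
\begin{equation}\label{spin}
\E\big[\sigma(u_1)\cdots\sigma(u_k)\big]=\Pf\big(Q(u_i,u_j);\,1-B(u_i)\big)\qquad\text{for all }k\text{ and }u_1>\dots>u_k>\ell .
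\end{equation}
\end{definition}

If $(x_i)$ is governed by $A$, then for $a>0$ the configuration $((x_i-b)/a)$ is governed by $x\mapsto aA(b+ax)$.

\subsection{Finite ensembles}
For $\bm p\in\R_+^n$, the \emph{$\bm p$-ensemble} is the probability measure on $\{x_1>\dots>x_n>0\}$ with density
\begin{equation}\label{ens}
\frac{\det(e^{-p_jx_i})_{1\le i,j\le n}}{\cN(\bm p)},\qquad
\cN(\bm p):=\prod_{j}\frac1{p_j}\prod_{i<j}\frac{p_j-p_i}{p_j+p_i}.
\end{equation}
Positivity follows from the total positivity of the exponential kernel. The normalization is de Bruijn's formula \cite{Bru} combined with Schur's Pfaffian. Coinciding parameters are understood by continuity. In particular, $p_1=\dots=p_n=1/2$ gives the eigenvalues of $XX^\top$ for a standard real Gaussian $n\times(n+1)$ matrix $X$.

For $c>0$, let $\mathcal V_c$ be the boundary of $\{\Re z>c,\ |\arg z|<\pi/3\}$, oriented upwards. The Pfaffian nature of \eqref{ens} is classical \cite{Rai}. We need it in the following form.

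\begin{proposition}\label{prop:finite}
The $\bm p$-ensemble is governed on $(0,\infty)$ by
\[
A(x)=\frac1{2\pi\iota}\int_{\mathcal V_c}g(z)e^{-zx}\dd z,\qquad g(z):=\prod_{j=1}^n\frac{p_j+z}{p_j-z},\qquad 0<c<\min_j p_j .
\]
\end{proposition}

\begin{proof}
By continuity we may take the $p_j$ distinct. By partial fractions, the signed measure $\mu:=(-1)^n\delta_0+A(s)\1_{s>0}\dd s$ satisfies $\int e^{-zs}\mu(\mathrm ds)=g(-z)$. It has total mass $1$. Since $g(z)g(-z)=1$, its convolution with its own reflection is $\delta_0$.

Let $\epsilon(\bm u):=\prod_{i<j}\sgn(u_i-u_j)=\Pf(\sgn(u_i-u_j);1)$. The normalization in \eqref{ens} says that $\cN(\bm p)=\int_{\R_+^n}e^{-\bm p\cdot\bm x}\epsilon(\bm x)\dd\bm x$. We apply this to the concatenation $(\bm z,\bm p)$ with $\bm z\in\R_+^k$. Since $\epsilon(\bm u,\bm x)=\epsilon(\bm u)\epsilon(\bm x)\prod_i\sigma(u_i)$, we get
\[
\int_{\R_+^k}e^{-\bm z\cdot\bm u}\,\epsilon(\bm u)\,\E\Big[\prod_i\sigma(u_i)\Big]\dd\bm u
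=\frac{\cN(\bm z,\bm p)}{\cN(\bm p)}=\cN(\bm z)\prod_{i=1}^kg(-z_i).
\]
Inverting the Laplace transform, for $u_1>\dots>u_k>0$,
\[
\E\Big[\prod_i\sigma(u_i)\Big]=\int\epsilon(\bm u-\bm s)\prod_i\1_{s_i<u_i}\,\mu(\mathrm ds_i),
\]
both sides being continuous there. As $\epsilon$ is a Pfaffian, the right side is the Pfaffian built from the cases $k=1,2$.

For $k=1$ it equals $1-B(u)$. For $k=2$ and $u>v$, put $y=u-s$ and $y'=v-s'$, and write
\[
\1_{y,y'>0}\sgn(y-y')=\sgn(y-y')-\1_{y>0>y'}+\1_{y'>0>y}-\1_{y,y'<0}\sgn(y-y').
\]
Against $\mu\otimes\mu$, the first term integrates to $1$ and the next two to $B(u)-B(v)$. The last one gives the integral term of $Q(u,v)$.
\end{proof}

\subsection{Infinite ensembles}
Suppose that \eqref{spin} holds. An interval $(v,u]$ then contains an odd number of points with probability $\frac12(1-Q(u,v))$. Along dyadic partitions of an interval $I$, the number of such odd cells increases to the number of points of odd multiplicity in $I$. By monotone convergence, the latter has mean $\int_I\rho$, where
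\begin{equation}\label{rho}
\rho(v):=-\tfrac12\partial_uQ(u,v)\big|_{u=v+}=\tfrac12A(v)\big(1-B(v)\big)+\int_0^\infty A(v+s)^2\dd s .
\end{equation}
For a simple configuration, $\rho$ is thus the intensity.

\begin{proposition}\label{prop:limit}
Let $\bm x^{(n)}$ be governed by $A_n$ on $(\ell_n,\infty)$, where $\ell_n\to-\infty$ or $\ell_n=-\infty$. Assume that $A_n\to A$ and $A_n'\to A'$ locally uniformly. Assume also that, for some $c>0$ and each $L$, we have $|A_n(x)|+|A_n'(x)|\le C_Le^{-cx}$ on $[-L,\infty)$ for all large $n$. Then $\bm x^{(n)}$ converges in law to a simple configuration governed by $A$ on $\R$. This property determines the law of the limit.
\end{proposition}

\begin{proof}
Take a subsequential limit in the compact space $[-\infty,\infty]^{\N}$. By \eqref{rho} and Fatou's lemma, it has no point at $+\infty$, and its mean number of points in an open interval $I\subset[-L,\infty)$ is at most $\int_I\rho$. It is therefore a configuration, and it almost surely avoids any given site. Hence the parities at finitely many sites converge in law, and \eqref{spin} passes to the limit.

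The points of odd multiplicity alone now account for the mean $\int_I\rho$, so the limit is simple. Finally, \eqref{spin} determines the law of $\sigma$, and a simple configuration is the set of jumps of $\sigma$.
\end{proof}

For a finite or infinite family $\bm p$ with $\sum_jp_j^{-3}<\infty$, set
\[
\hat g(z):=\prod_j\frac{p_j+z}{p_j-z}\,e^{-2z/p_j}=\exp\sum_jh(z/p_j),\qquad h(w):=\log\frac{1+w}{1-w}-2w .
\]
We have $h(w)=\frac23w^3+O(|w|^5)$ near $0$, and
\[
\frac{\mathrm d}{\mathrm ds}\Re h(se^{\pm\iota\pi/3})=-\frac{s^2(2+s^2)}{1+s^2+s^4}\le-\min(s^2,1).
\]
Consequently
\begin{equation}\label{ray}
\log|\hat g(z)|\le-\frac13\sum_j\min\Big(\frac{|z|^3}{p_j^3},\frac{|z|}{p_j}\Big)\qquad\text{for }\arg z=\pm\frac\pi3 .
\end{equation}

Given $\ba\in\R_+^N$ and $M\in\N\cup\{\infty\}$, let $\bm p^M$ be the family of the numbers $2\alpha_j+2k$ with $1\le j\le N$ and $0\le k<M$. We write $g_M,\hat g_M$ for the associated functions. With the notation \eqref{G} and \eqref{mk}, the Weierstrass product gives
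\begin{equation}\label{weier}
G_{\ba}(z)=e^{mz}\hat g_\infty(z),\qquad \kappa^3=2\sum_{p\in\bm p^\infty}p^{-3}.
\end{equation}

\begin{proposition}\label{prop:alpha}
As $M\to\infty$, the $\bm p^M$-ensemble shifted by $-N\log M$ converges in law to a configuration governed on $\R$ by
\[
A_{\ba}(x):=\frac1{2\pi\iota}\int_{\mathcal V_c}G_{\ba}(z)e^{-zx}\dd z,\qquad 0<c<2\min_j\alpha_j .
\]
We call it the \emph{$\ba$-process}. For $0<q<2\min_j\alpha_j$ it satisfies
\begin{equation}\label{mean}
\E\Big[\int_\R qe^{qx}\1_{\sigma(x)=-1}\dd x\Big]=\tfrac12G_{\ba}(q).
\end{equation}
\end{proposition}

\begin{proof}
The shift replaces $g_M(z)$ by $M^{-Nz}g_M(z)=e^{m_Mz}\hat g_M(z)$, where
\[
m_M=\sum_{j=1}^N\sum_{0\le k<M}\frac1{\alpha_j+k}-N\log M\longrightarrow m .
\]
This function converges to $G_{\ba}$ locally uniformly on $\mathcal V_c$. Since $\sum_{p\in\bm p^\infty}1/p=\infty$, the bound \eqref{ray} shows that for every $K$ it is at most $C_Ke^{-K|z|}$ on $\mathcal V_c$, for all large $M$. For $x\ge-L$ and $z\in\mathcal V_c$ we have $|e^{-zx}|\le e^{-c(x+L)}e^{L|z|}$. Proposition \ref{prop:limit} therefore applies.

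The left side of \eqref{mean} is $\frac12\int qe^{qx}B(x)\dd x$. For the shifted ensemble, this expression taken over $(-N\log M,\infty)$ equals $\frac12M^{-Nq}(g_M(q)-1)$. We conclude by dominated convergence, using $0\le B\le2$ and a choice of $c>q$.
\end{proof}

\begin{proposition}\label{prop:airy}
The GOE Airy point process is governed by the Airy function $\Ai$. If $(x_i)$ is the $\ba$-process and $\ba$ varies so that $\kappa\min_j\alpha_j\to\infty$, then $((x_i-m)/\kappa)$ converges in law to $(\fa_i)$.
\end{proposition}

\begin{proof}
Consider any sequence of families $\bm p$. Put $\kappa^3=2\sum_jp_j^{-3}$ and assume that $P:=\kappa\min_jp_j\to\infty$. Then
\begin{equation}\label{cubic}
\log\hat g(z/\kappa)=z^3/3+O(|z|^5/P^2)\qquad\text{for }|z|\le P/2 .
\end{equation}
On the rays $\arg z=\pm\pi/3$, \eqref{ray} gives $\log|\hat g(z/\kappa)|\le-\frac16\min(|z|^3,P^2|z|)$. It follows that
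\begin{equation}\label{scaledA}
x\longmapsto\frac1{2\pi\iota}\int_{\mathcal V_c}\hat g(z/\kappa)e^{-zx}\dd z,
\end{equation}
with $c=1$, converges to $\Ai$ in the sense required by Proposition \ref{prop:limit}.

Take first $p_1=\dots=p_n=1/2$, so that $\kappa^3=16n$. Then \eqref{scaledA} governs the rescaled Wishart eigenvalues $(x_i-4n)/\kappa$ on $(-4n/\kappa,\infty)$. These converge in law to $(\fa_i)$ by \cite[Theorem 1.4]{RRV}, which proves the first claim. For the second claim take $\bm p=\bm p^\infty$. By \eqref{weier}, the function \eqref{scaledA} then governs $((x_i-m)/\kappa)$.
\end{proof}

\section{Laplace transforms of alternating sums and of the polymer}\label{sec:laplace}

\subsection{Contour integrals}
For $r>0$ and $\ba,\bl\in\C^n$, set
\[
\Omega_{\ba}(\bl):=s_n(\bl)\,r^{\sum_i(\alpha_i-\lambda_i)}\,
\frac{\prod_{i,j}\Gamma(\lambda_i-\alpha_j)\Gamma(\lambda_i+\alpha_j)}{\prod_{i\le j}\Gamma(\alpha_i+\alpha_j)\prod_{i<j}\Gamma(\lambda_i+\lambda_j)} .
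\]
Here $s_n$ is the Sklyanin density
\[
s_n(\bl):=\frac1{(2\pi\iota)^nn!}\prod_{i\ne j}\frac1{\Gamma(\lambda_i-\lambda_j)}
=\frac1{(2\pi\iota)^nn!}\prod_{i<j}\frac{(\lambda_j-\lambda_i)\sin\pi(\lambda_i-\lambda_j)}{\pi}.
\]
The only exact formula for the polymer that we need is the point-to-half-line formula of Bisi and Zygouras, with all their parameters $\beta_j$ equal to $b$.

\begin{theorem}[{\cite[Theorem 3.16]{BZ}}]\label{thm:BZ}
Let $\ba\in\R_+^n$ and $b>0$. On $\{(i,j)\colon i\le n,\ i+j\le2n+1\}$ take independent weights, with $W_{i,j}^{-1}\sim\mathrm{Gamma}(\alpha_i+b,1)$ for $j\le n$ and $W_{i,j}^{-1}\sim\mathrm{Gamma}(\alpha_i+\alpha_{2n+1-j},1)$ for $j>n$. Let $Z^{(b)}$ be the partition function of the directed paths in this set from $(1,1)$ to the line $i+j=2n+1$. Then, for $\delta>\max_j\alpha_j$,
\[
\E\big[e^{-rZ^{(b)}}\big]=\int_{(\delta+\iota\R)^n}\Omega_{\ba}(\bl)\prod_{i=1}^n\Big(\frac{\Gamma(b+\lambda_i)}{\Gamma(b+\alpha_i)}\Big)^{n}\dd\bl .
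\]
\end{theorem}

We will compare it with the integral
\begin{equation}\label{I}
I_n(r;\ba,\bb):=\int_{\mathcal C^n}U_n(\bl;\ba,\bb)\dd\bl,\qquad
U_n(\bl;\ba,\bb):=\Omega_{\ba}(\bl)\prod_{i,j}\frac{\Gamma(\beta_j-\lambda_i)}{\Gamma(\beta_j-\alpha_i)},
\end{equation}
where $I_0:=1$ and the parameters lie in
\[
\mathcal D_n:=\big\{(\ba,\bb)\in\C^{2n}\colon \Re\alpha_i>0,\ \Re\beta_j>0,\ \beta_j-\alpha_i\notin\{0,-1,-2,\dots\}\text{ for all }i,j\big\}.
\]
In each variable, $U_n$ has \emph{left poles} $\pm\alpha_j-k$ and \emph{right poles} $\beta_j+k$, for integers $k\ge0$. Their positions do not depend on the other variables. The contour $\mathcal C$ separates the two families. It consists of an upward line $\Re\lambda=\delta\in(0,\min_j\Re\beta_j)$ avoiding the poles, together with small positively oriented loops around the left poles lying to the right of that line.

On vertical strips and away from the poles, Stirling's formula bounds $|U_n|$ by a polynomial times $\prod_ie^{-3\pi|\Im\lambda_i|/2}$. Indeed, using $|\Im(\lambda_i\pm\lambda_j)|\le|\Im\lambda_i|+|\Im\lambda_j|$, the coefficient of $|\Im\lambda_i|$ in the exponent is at most
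\[
-\tfrac{3\pi}2n+\pi(n-1)+\tfrac\pi2(n-1)=-\tfrac{3\pi}2 .
\]
Thus $I_n$ does not depend on the choice of $\mathcal C$ and is holomorphic on $\mathcal D_n$. It is symmetric in $\ba$ and in $\bb$ separately.

Let a prime denote deletion of the last coordinate. If $\alpha_n$ is a simple pole, cancelling Gamma factors gives
\begin{equation}\label{res}
2\pi\iota\,n\Res_{\lambda_n=\alpha_n}U_n(\bl;\ba,\bb)=U_{n-1}(\bl';\ba',\bb')\prod_{l<n}\frac{\Gamma(\beta_n-\lambda_l)\,\Gamma(\alpha_n-\alpha_l)}{\Gamma(\alpha_n-\lambda_l)\,\Gamma(\beta_n-\alpha_l)} .
\end{equation}

\begin{lemma}\label{lem:pinch}
Let the parameters tend, within $\mathcal D_n$, to a point $(\ba,\bb)$ whose coordinates have positive real parts. Suppose that at this point $\beta_n=\alpha_n$, and that no other difference $\beta_j-\alpha_i$ is a non-positive integer. Then $I_n$ tends to $I_{n-1}(r;\ba',\bb')$.
\end{lemma}

\begin{proof}
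Near the limit point, $\alpha_n$ is a simple pole, and it is the only left pole that approaches a right pole. Take $\delta<\Re\alpha_n$ and write $\mathcal C$ as the loop around $\alpha_n$ plus a contour $\mathcal C_0$. The latter can be kept fixed and away from all poles. Now expand $\mathcal C^n$.

The terms with two or more variables on the loop vanish, because $s_n$ vanishes on the diagonals. The integral over $\mathcal C_0^n$ tends to zero, because of the factor $1/\Gamma(\beta_n-\alpha_n)$. The $n$ remaining terms add up to the integral of \eqref{res} over $\mathcal C_0^{n-1}$. The product over $l$ in \eqref{res} becomes $1$ in the limit, and $\mathcal C_0$ separates the poles of $U_{n-1}$.
\end{proof}

\subsection{Alternating sums over finite ensembles}
For $\ba\in\R_+^n$, let $(x_i)$ be the $2\ba$-ensemble and set
\[
X:=\sum_{i=1}^n(-1)^{i-1}(e^{x_i}-1)\ge0,\qquad L(r;\ba):=\E[e^{-rX}],
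\]
with $L:=1$ for $n=0$. By taking divided differences of the columns in \eqref{ens}, we see that $\det(e^{-p_jx_i})/\prod_{i<j}(p_j-p_i)$ is entire in $\bm p$. It is bounded by a polynomial in $\bm x$ times $\exp(-\min_j\Re p_j\sum_ix_i)$. Hence $L(r;\cdot)$ extends to a symmetric holomorphic function on $\{\Re\alpha_j>0\text{ for all }j\}$.

The next proposition is the key step.

\begin{proposition}\label{prop:key}
If $(\ba,\ba+1)\in\mathcal D_n$, where $\ba+1=(\alpha_1+1,\dots,\alpha_n+1)$, then
\[
L(r;\ba)=I_n(r;\ba,\ba+1).
\]
\end{proposition}

\begin{proof}
The set of admissible $\ba$ is connected. By analytic continuation, we may therefore assume that the $\alpha_j$ are real and distinct, with $\max_j\alpha_j<\delta<\min_j\alpha_j+1$ for some $\delta$. We then take $\mathcal C=\delta+\iota\R$.

Let $\chi$ be $1$ for odd $n$ and $0$ for even $n$. Write $|\ba|=\sum_j\alpha_j$, and let $\ba^{(j)}$ be $\ba$ with $\alpha_j$ removed. We show that both sides of the identity satisfy
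\begin{equation}\label{ode}
\big(2|\ba|+\chi r-r\partial_r\big)F(r;\ba)=\sum_{j=1}^nc_j\,F(r;\ba^{(j)}),\qquad c_j:=2\alpha_j\prod_{l\ne j}\frac{\alpha_j+\alpha_l}{\alpha_j-\alpha_l}.
\end{equation}
This suffices, by induction on $n$. Indeed, the difference of the two sides is then a multiple of $r^{2|\ba|}e^{\chi r}$. It is also bounded as $r\to\infty$, since $0\le L\le1$ and $I_n=O(r^{|\ba|-n\delta})$.

\emph{The ensemble.} Put $x_n=s$ and $x_i=s+x_i'$ for $i<n$. Then $X+\chi=e^s(X'+\chi)$, where $X'$ is the alternating sum for the $n-1$ points $x_i'$. We expand the determinant in \eqref{ens} along its last row and use $(-1)^{n+j}\cN(2\ba^{(j)})/\cN(2\ba)=c_j$. This gives
\[
e^{-\chi r}L(r;\ba)=\int_0^\infty e^{-2|\ba|s}e^{-\chi re^s}\sum_jc_j\,L(re^s;\ba^{(j)})\dd s .
\]
Substituting $r'=re^s$ and differentiating in $r$ yields \eqref{ode}.

\emph{The integral.} Write $U(\bl)=U_n(\bl;\ba,\ba+1)$, and let $\bm e_k$ be the $k$-th unit vector. Since $\Gamma(\lambda-\alpha)\Gamma(1+\alpha-\lambda)=\pi/\sin\pi(\lambda-\alpha)$, we have
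\[
\frac{U(\bl+\bm e_k)}{U(\bl)}=-\frac1r\prod_{j}(\lambda_k+\alpha_j)\prod_{l\ne k}\frac{\lambda_k+1-\lambda_l}{(\lambda_k-\lambda_l)(\lambda_k+\lambda_l)} .
\]
Therefore the function
\[
V_k(\bl):=r\,U(\bl)\prod_{l\ne k}\frac{\lambda_k+\lambda_l-1}{\lambda_k-\lambda_l}
\]
satisfies
\begin{equation}\label{shift}
V_k(\bl+\bm e_k)=-U(\bl)\,\frac{\prod_j(\lambda_k+\alpha_j)}{\prod_{l\ne k}(\lambda_k-\lambda_l)} .
\end{equation}
Summing the residues of $\frac1{2z}\prod_l\frac{z+y_l}{z-y_l}$ with $y_l=\lambda_l-\frac12$, and those of $\prod_l\frac{z+\alpha_l}{z-\lambda_l}$, we obtain
\[
\sum_k\prod_{l\ne k}\frac{\lambda_k+\lambda_l-1}{\lambda_k-\lambda_l}=\chi,\qquad
\sum_k\frac{\prod_j(\lambda_k+\alpha_j)}{\prod_{l\ne k}(\lambda_k-\lambda_l)}=\sum_i(\alpha_i+\lambda_i).
\]
Consequently
\begin{equation}\label{total}
\sum_k\big[V_k(\bl)-V_k(\bl+\bm e_k)\big]=\Big(\chi r+\sum_i(\alpha_i+\lambda_i)\Big)U(\bl)=\big(2|\ba|+\chi r-r\partial_r\big)U(\bl).
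\end{equation}

We integrate \eqref{total} over $\mathcal C^n$. The $k$-th term on the left gives $-2\pi\iota$ times the sum of the residues of $V_k$ in the strip $\delta<\Re\lambda_k<\delta+1$. The poles at $\lambda_k=\lambda_l$ are cancelled by $s_n$, so only the poles $\lambda_k=\alpha_j+1$ remain. By \eqref{shift} and symmetry, the total is
\[
\sum_j\int_{\mathcal C^{n-1}}\frac{\prod_i(\alpha_j+\alpha_i)}{\prod_{l<n}(\alpha_j-\lambda_l)}\;2\pi\iota\,n\Res_{\lambda_n=\alpha_j}U(\bl)\dd\bl' .
\]
By \eqref{res}, after relabelling the parameters,
\[
2\pi\iota\,n\Res_{\lambda_n=\alpha_j}U(\bl)=U_{n-1}(\bl';\ba^{(j)},\ba^{(j)}+1)\,\frac{\prod_{l<n}(\alpha_j-\lambda_l)}{\prod_{l\ne j}(\alpha_j-\alpha_l)} .
\]
The total is thus $\sum_jc_jI_{n-1}(r;\ba^{(j)},\ba^{(j)}+1)$, which proves \eqref{ode}.
\end{proof}

When the parameters form arithmetic progressions, one variable per progression is enough.

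\begin{proposition}\label{prop:prog}
Let $\bm\nu\in\N^N$ and $(\ba,\ba+\bm\nu)\in\mathcal D_N$. Then
\[
L\big(r;(\alpha_j+k)_{1\le j\le N,\ 0\le k<\nu_j}\big)=I_N(r;\ba,\ba+\bm\nu).
\]
\end{proposition}

\begin{proof}
We use induction on $\sum_j(\nu_j-1)$, for all $N$ at once. The base case is Proposition \ref{prop:key}.

By symmetry we may assume $\nu_N\ge2$. By continuity we may assume that no two of the $\alpha_j$ differ by an integer. Apply the induction hypothesis to $N+1$ progressions, with starting points $(\alpha_1,\dots,\alpha_N,\zeta)$ and lengths $(\nu_1,\dots,\nu_{N-1},\nu_N-1,1)$. Now let $\zeta\to\alpha_N+\nu_N-1$. The left side converges to the required one.

On the right side, the only difference that becomes a non-positive integer is $\beta_N-\zeta\to0$. By Lemma \ref{lem:pinch} and symmetry in $\bb$, the parameters $\zeta$ and $\beta_N$ are deleted in the limit. The parameter $\beta_{N+1}=\zeta+1$ survives and tends to $\alpha_N+\nu_N$.
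\end{proof}

\subsection{Point-to-line polymer}
For $\delta>\max_j\alpha_j$, let $\mathcal H$ be the positively oriented boundary of the half-strip $\{\Re\lambda<\delta,\ |\Im\lambda|<1\}$.

\begin{theorem}\label{thm:main}
Let $N\ge1$ and $\ba\in\R_+^N$, and let $(x_i)$ be the $\ba$-process. Then
\[
Z_N\law\sum_{i\ge1}(-1)^{i-1}e^{x_i}.
\]
For all $r>0$, the common Laplace transform is the absolutely convergent integral
\begin{equation}\label{hairpin}
\E\big[e^{-rZ_N}\big]=\int_{\mathcal H^N}\Omega_{\ba}(\bl)\dd\bl .
\end{equation}
\end{theorem}

\begin{proof}
Take $n=N$ in Theorem \ref{thm:BZ} and let $b\to\infty$. For $j\le N$ we have $bW_{i,j}\to1$ in probability. Every path visits at least $N$ sites in the first $N$ columns, with equality exactly when it follows the first row up to $(1,N+1)$. The weights in the remaining columns form a translate of \eqref{weights}. Hence $b^NZ^{(b)}\to Z_N$ in law, and
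\begin{equation}\label{limb}
\E\big[e^{-rZ_N}\big]=\lim_{b\to\infty}\int_{(\delta+\iota\R)^N}\Omega_{\ba}(\bl)\prod_i\Big(b^{\alpha_i-\lambda_i}\frac{\Gamma(b+\lambda_i)}{\Gamma(b+\alpha_i)}\Big)^{N}\dd\bl .
\end{equation}

Next, let $X_M$ be the variable $X$ for the $\bm p^M$-ensemble. Up to an error of at most $M^{-N}$, the variable $M^{-N}X_M$ is the alternating sum of exponentials over the shifted ensemble. By Proposition \ref{prop:alpha}, it converges in law to $S:=\sum_i(-1)^{i-1}e^{x_i}$. We apply Proposition \ref{prop:prog} with $\nu_j=M$ and with $rM^{-N}$ in place of $r$. For large $M$ the line $\delta+\iota\R$ separates the poles, so
\begin{equation}\label{limM}
\E\big[e^{-rS}\big]=\lim_{M\to\infty}\int_{(\delta+\iota\R)^N}\Omega_{\ba}(\bl)\prod_{i,j}\Big(M^{\lambda_i-\alpha_i}\frac{\Gamma(\alpha_j+M-\lambda_i)}{\Gamma(\alpha_j+M-\alpha_i)}\Big)\dd\bl .
\end{equation}

All the factors in large parentheses in \eqref{limb} and \eqref{limM} tend to $1$. By Lemma \ref{lem:app}, both limits equal the right side of \eqref{hairpin}. So $Z_N$ and $S$ have the same Laplace transform.
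\end{proof}

\subsection{Fredholm Pfaffians}
For a $2\times2$ matrix kernel $K$ with $K(x,y)=-K(y,x)^\top$, the Fredholm Pfaffian \cite{Rai} is
\[
\Pf(J+K):=1+\sum_{k\ge1}\frac1{k!}\int_{\R^k}\Pf\big(K(u_i,u_j)\big)_{1\le i,j\le k}\dd\bm u .
\]
Given $A$ and $\phi$, we define $K=K_{A,\phi}$ by
\begin{equation}\label{K}
\begin{aligned}
K_{11}(x,y)&:=\sgn(x-y)\big(e^{-|\phi(x)-\phi(y)|}-1\big)-e^{-\phi(x)}+e^{-\phi(y)},\\
K_{12}(x,y)&:=-K_{21}(y,x):=\tfrac12\big(e^{-\phi(x)}-1\big)A(y),\\
K_{22}(x,y)&:=\tfrac14\int_0^\infty\big[A'(x+s)A(y+s)-A(x+s)A'(y+s)\big]\dd s .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:pf}
Consider a configuration governed by $A$ that is a limit, as in Proposition \ref{prop:limit}, of shifted and rescaled finite ensembles. Let $\phi(x)=re^{ax}$ with $r,a>0$. Suppose that $|A(x)|+|A'(x)|\le Ce^{\eta|x|}$ for $x\le0$, with $0<\eta<a$. Then
\[
\E[e^{-S_\phi}]=\Pf(J+K_{A,\phi}),
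\]
and the series converges absolutely.
\end{lemma}

\begin{proof}
We first prove the formula for a finite ensemble governed by $A$ on $(\ell,\infty)$, and for $\phi$ vanishing on $(-\infty,-L]$ with $-L>\ell$.

Adding a point at $-\infty$ if needed, assume that the number $n$ of points is odd. Put $\tau_i=e^{-\phi(x_i)}$ for $i\le n$, and $\tau_{n+1}=1$. Then
\[
e^{-S_\phi}=\tau_1\tau_2^{-1}\tau_3\cdots\tau_{n+1}^{-1}=\Pf(\tau_i/\tau_j)_{1\le i<j\le n+1}.
\]
Subtract the last row and column from all the others. The entries above the diagonal become $1+K_{11}(x_i,x_j)$ for $j\le n$, and $1+(\tau_i-1)$ for $j=n+1$. The formula for the Pfaffian of a sum \cite[Lemma 4.2]{Ste} then gives
\[
e^{-S_\phi}=\sum_{k\ge0}(-1)^{\binom k2}\sum_{i_1<\dots<i_k\le n}\ \prod_{l=1}^k(-1)^{i_l-1}\,\Pi_k(x_{i_1},\dots,x_{i_k}),
\]
where $\Pi_k(\bm u):=\Pf\big(K_{11}(u_i,u_j);\,e^{-\phi(u_i)}-1\big)$ and $\Pi_0:=1$. Note that $\Pi_k$ vanishes if one of its arguments is below $-L$.

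As a measure, $\mathrm d\sigma=2\sum_i(-1)^{i-1}\delta_{x_i}$. The expectation of the inner sum is therefore the integral of $\Pi_k$, over $u_1>\dots>u_k$, against
\[
2^{-k}\partial_{u_1}\cdots\partial_{u_k}\E\Big[\prod_i\sigma(u_i)\Big]=\Pf\big(K_{22}(u_i,u_j);\,\tfrac12A(u_i)\big).
\]
Here we used \eqref{spin} and $\partial_u\partial_vQ=4K_{22}$.

On the other hand, list the first components of $(K(u_i,u_j))_{i,j\le k}$ before the second ones. This costs a sign $(-1)^{\binom k2}$. The off-diagonal block has rank one, so in the expansion of the Pfaffian it is used once if $k$ is odd and not at all if $k$ is even. Thus
\[
\Pf\big(K(u_i,u_j)\big)=(-1)^{\binom k2}\,\Pi_k(\bm u)\,\Pf\big(K_{22}(u_i,u_j);\,\tfrac12A(u_i)\big),
\]
which proves the formula in this case.

We now pass to the limit. For $x>y$ we have
\[
K_{11}(x,y)=\big(1-e^{-\phi(y)}\big)\big(e^{-(\phi(x)-\phi(y))}-1\big).
\]
With $w:=\min(1,\phi)$, it follows that $|K_{11}(x,y)|\le w(x)w(y)$ and $|e^{-\phi}-1|\le w$. If $|A|\le d$ and $|K_{22}(x,y)|\le d(x)d(y)$ on the support of $w$, Hadamard's inequality gives
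\[
\big|\Pf\big(K(u_i,u_j)\big)\big|\le(2k)^{k/2}\prod_iw(u_i)d(u_i).
\]

Take first $\phi_L:=(\phi-\phi(-L))_+$ and $d(x)=C_Le^{-cx}$. Dominated convergence transfers the formula for $\phi_L$ from the finite ensembles to their limit. Then let $L\to\infty$. We may now take $d(x)=Ce^{\eta|x|}$ for $x\le0$ and $d(x)=Ce^{-cx}$ for $x>0$. Since $\int\min(1,\phi)\,d<\infty$, dominated convergence applies again.
\end{proof}

\begin{theorem}\label{thm:pf}
For $N\ge3$, $\ba\in\R_+^N$ and $r>0$,
\[
\E\big[e^{-rZ_N}\big]=\Pf\big(J+K_{A_{\ba},\phi}\big),\qquad\phi(x)=re^x .
\]
\end{theorem}

\begin{proof}
By Stirling's formula, $|G_{\ba}(z)|\le C(C/|z|)^{N\Re z}$ for $|z|\ge1$ and $\pi/3\le|\arg z|\le\pi/2$. Fix $\eta\in(2/3,1)$, so that $N\eta>2$. In the integrals for $A_{\ba}$ and $A_{\ba}'$ we may then deform $\mathcal V_c$ into a contour in $\{0<\Re z\le\eta\}$ whose unbounded parts lie on $\Re z=\eta$. Both integrals remain absolutely convergent. Hence $|A_{\ba}(x)|+|A_{\ba}'(x)|\le Ce^{\eta|x|}$ for $x\le0$. The claim follows from Theorem \ref{thm:main} and Lemma \ref{lem:pf}.
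\end{proof}

\section{Scaling limits}\label{sec:limits}

\subsection{The flat KPZ equation}
Let $\cZ$ be the mild It\^o solution of \eqref{SHE} with $\cZ(0,\cdot)\equiv1$. The law of $\cZ(t,x)$ does not depend on $x$.

We use the following case of a theorem of Alberts, Khanin and Quastel \cite[Theorem 2.1]{AKQ}. Let $\omega(k,x)$ be i.i.d.\ standard Gaussians, let $\beta_n=\beta n^{-1/4}$, and let $\mathbf E$ denote expectation over a simple random walk $(R_k)$ started at $0$. Then
\begin{equation}\label{AKQ}
Y_n':=\mathbf E\Big[\prod_{k=1}^ne^{\beta_n\omega(k,R_k)-\beta_n^2/2}\Big]\longrightarrow\cZ(4\beta^4,0)\qquad\text{in law}.
\end{equation}
In \cite{AKQ} the limit is written as the chaos series at time $1$ with noise strength $\sqrt2\beta$. This is the same law, by Brownian scaling.

\begin{lemma}\label{lem:weak}
If $\alpha_1=\dots=\alpha_N=\sqrt{N/t}$, then $Z_N/\E[Z_N]\to\cZ(t,0)$ in law.
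\end{lemma}

\begin{proof}
Put $n=N-1$, $\beta^2=\sqrt t/2$ and $\xi=W/\E[W]$, where $W$ is a generic weight. The weight at $(1,1)$ contributes a factor that tends to $1$. Apart from it, $Z_N/\E[Z_N]$ equals $Y_n:=\mathbf E[\prod_{k=1}^n\xi(k,R_k)]$, with i.i.d.\ copies of $\xi$. Moreover
\[
\operatorname{Var}\xi=\frac1{2\alpha_1-2}\sim\beta_n^2 .
\]

Let $\xi':=e^{\beta_n\omega-\beta_n^2/2}$. The variables $(\xi-1)/\beta_n$ and $(\xi'-1)/\beta_n$ are centered and asymptotically standard Gaussian, and their variances tend to $1$. They can therefore be coupled so that their difference tends to $0$ in $L^2$. We use this coupling independently at each site. The entries $v_{11},v_{12},v_{22}$ of the covariance matrix of $(\xi,\xi')$ are then all $(1+o(1))\beta^2/\sqrt n$, and
\[
\E\big[(Y_n-Y_n')^2\big]=\Lambda_n(v_{11})-2\Lambda_n(v_{12})+\Lambda_n(v_{22}),\qquad\Lambda_n(v):=\mathbf E^{\otimes2}\big[(1+v)^{O_n}\big].
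\]
Here $O_n$ counts the meetings of two independent walks at times $1,\dots,n$.

Two such walks meet at time $l$ with probability at most $l^{-1/2}$. So the coefficient of $(v\sqrt n)^k$ in $\Lambda_n(v)$ is at most $\pi^{k/2}/\Gamma(1+k/2)$. The functions $\Lambda_n(\cdot/\sqrt n)$ are thus equicontinuous on bounded sets. Hence $Y_n-Y_n'\to0$ in $L^2$, and \eqref{AKQ} concludes the proof.
\end{proof}

\begin{theorem}\label{thm:kpz}
For every $t>0$,
\[
\cZ(t,0)\law2e^{-t/24}\sum_{i\ge1}(-1)^{i-1}e^{t^{1/3}\fa_i/2}.
\]
Moreover, for every $r>0$,
\[
\E\big[e^{-r\cZ(t,0)}\big]=\Pf\big(J+K_{\Ai,\phi}\big),\qquad\phi(x)=2r\,e^{-t/24+t^{1/3}x/2}.
\]
\end{theorem}

\begin{proof}
Take $\alpha_j=\alpha:=\sqrt{N/t}$ for all $j$. Since $-\psi''(\alpha)\sim\alpha^{-2}$, we have $\kappa\to t^{1/3}/2$ and $\kappa\alpha\to\infty$. There are $2^{N-1}$ paths, so by \eqref{weier}
\[
\E[Z_N]=\frac{2^{N-1}}{(2\alpha-1)^N}=\tfrac12G_{\ba}(1)=\tfrac12e^m\hat g_\infty(1).
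\]
By \eqref{cubic} with $z=\kappa$, we have $\hat g_\infty(1)\to e^{t/24}$. Theorem \ref{thm:main} now gives
\[
\frac{Z_N}{\E[Z_N]}\law2e^{-t/24+o(1)}\sum_{i\ge1}(-1)^{i-1}e^{\kappa\tilde x_i},\qquad\tilde x_i:=\frac{x_i-m}\kappa .
\]
The identity in law follows from Lemma \ref{lem:weak} and Proposition \ref{prop:airy}.

The Pfaffian formula follows from Lemma \ref{lem:pf}. Indeed, $(\fa_i)$ is a limit of finite ensembles by the proof of Proposition \ref{prop:airy}, and $\Ai$ and $\Ai'$ grow at most polynomially at $-\infty$.
\end{proof}

\begin{remark}\label{rem:CLD}
As a check, \eqref{spin} with $k=1,2$ shows that the right side of \eqref{kpz} has mean $1$ and second moment $e^{t/4}(1+\operatorname{erf}(\sqrt t/2))$. These are the known moments of $\cZ(t,0)$.

The first order term of our Pfaffian is $\frac12\int(e^{-\phi}-1)\Ai$, which is the one-string term (20) of \cite{CLD}. Furthermore, with $z_1=\phi(x)$ and $z_2=\phi(y)$,
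\[
K_{11}(x,y)=\sinh(z_2-z_1)+e^{-z_2}-e^{-z_1}+\sgn(z_1-z_2)\big(\cosh(z_1-z_2)-1\big).
\]
The first three terms are the elementary part of the function $F$ in \cite[(19)]{CLD}. In place of the last term, their kernel has integrals of Bessel and hypergeometric functions. We do not carry out a term by term identification of the two series here.
\end{remark}

\subsection{Tracy--Widom fluctuations}

\begin{theorem}\label{thm:goe}
For each $N$ let $\ba\in\R_+^N$ be arbitrary, and define $m$ and $\kappa$ by \eqref{mk}. Assume that $\kappa\to\infty$. Then $Y_N:=(\log Z_N-m)/\kappa$ converges in law to the GOE Tracy--Widom variable $\fa_1$ if and only if $\kappa\min_j\alpha_j\to\infty$.
\end{theorem}

\begin{proof}
We realize $Z_N$ as the alternating sum of Theorem \ref{thm:main}, so that
\begin{equation}\label{sandwich}
e^{x_1}-e^{x_2}\le Z_N\le e^{x_1}.
\end{equation}
Suppose that $\kappa\min_j\alpha_j\to\infty$. By Proposition \ref{prop:airy}, $(x_1-m)/\kappa\to\fa_1$ and $(x_1-x_2)/\kappa\to\fa_1-\fa_2>0$ in law. Thus $x_1-x_2\to\infty$, and $\log Z_N-x_1\to0$ in probability by \eqref{sandwich}. This proves sufficiency.

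Conversely, suppose that $P:=2\kappa\min_j\alpha_j$ tends to a finite limit $P_0$ along a subsequence. By \eqref{weier}, $P_0\ge2^{1/3}$. Fix $0<s<c<P_0$ and consider \eqref{scaledA} for $\bm p=\bm p^\infty$.

On the rays of $\mathcal V_c$ we have $|\hat g_\infty(z/\kappa)|\le1$ by \eqref{ray}. On its vertical segment, the numbers $z/(\kappa p)$ stay in a compact subset of $\{|\arg w|\le\pi/3,\ \Re w<1\}\cup\{0\}$, where $|h(w)|\le C|w|^3$. So $\hat g_\infty(z/\kappa)$ is bounded there too, uniformly along the subsequence. Hence \eqref{scaledA} is at most $Ce^{-cx}$ in modulus for $x\ge1$. By \eqref{rho} and \eqref{sandwich},
\[
\mathbb P(Y_N>x)\le Ce^{-cx}\qquad\text{for }x\ge1,
\]
and the variables $e^{sY_N}$ are uniformly integrable.

Now put $q=s/\kappa$, which is less than $1$ for large $N$. The variable $Z_N$ is the Lebesgue measure of the set $O:=\{y>0\colon\sigma(\log y)=-1\}$. Since $y^{q-1}$ is decreasing, $Z_N^q\ge\int_Oqy^{q-1}\dd y$. Every factor of $\hat g_\infty(q)$ is at least $1$, so \eqref{mean} and \eqref{weier} give
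\[
\E\big[e^{sY_N}\big]\ge\tfrac12\hat g_\infty(q)\ge\frac1{2e^2}\,\frac{P+s}{P-s}.
\]
If $Y_N$ converged to $\fa_1$, it would follow that $\E[e^{s\fa_1}]\to\infty$ as $s\uparrow P_0$. This is impossible, because the Tracy--Widom law has finite exponential moments of all orders.
\end{proof}

\begin{remark}
In the homogeneous case $\alpha_j=\alpha=\alpha(N)$, we always have $(\kappa\alpha)^3\ge N/4$. Also, $\kappa\to\infty$ exactly when $\alpha=o(\sqrt N)$. The GOE limit therefore holds in this entire range, including $\alpha\to0$ at any speed. At $\alpha=\sqrt{N/t}$ it gives way to the law of Theorem \ref{thm:kpz}.
\end{remark}

\appendix
\section{Estimates on Gamma functions}\label{app}

The function $\Omega_{\ba}$ alone need not be integrable on vertical lines. We therefore bend the contours before passing to the limit.

\begin{lemma}\label{lem:app}
The integral in \eqref{hairpin} converges absolutely. It equals both the limit in \eqref{limb} and the limit in \eqref{limM}.
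\end{lemma}

\begin{proof}
Write $\lambda=\delta-x+\iota y$ with $x\ge0$, and $\langle\lambda\rangle:=2+x+|y|$. We work in the region $\mathcal R$ where $x=0$ or $|y|\ge1$, which contains no poles. The symbol $\lesssim$ hides a factor $C^{1+x}\langle\lambda\rangle^C$ for each variable involved.

For fixed real $a>-\delta$ and $a'>\delta$, Stirling's formula and the recursion $\Gamma(z+1)=z\Gamma(z)$ give on $\mathcal R$
\begin{equation}\label{stirling}
|\Gamma(a+\lambda)|\lesssim\langle\lambda\rangle^{-x}e^{-\pi|y|/2},\qquad
|\Gamma(a'-\lambda)|\lesssim\langle\lambda\rangle^{x}e^{-\pi|y|/2},
\end{equation}
as well as
\[
|\Gamma(\lambda_1+\lambda_2)|^{-1}\lesssim\big(\langle\lambda_1\rangle+\langle\lambda_2\rangle\big)^{x_1+x_2}e^{\pi(|y_1|+|y_2|)/2}.
\]
For every $\varepsilon>0$ we have $1+u\le C_\varepsilon e^{\varepsilon u}$ for $u\ge0$. Since $x_1\le\langle\lambda_1\rangle$, it follows that
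\[
\big(\langle\lambda_1\rangle+\langle\lambda_2\rangle\big)^{x_1}\le C_\varepsilon^{x_1}\langle\lambda_1\rangle^{x_1}e^{\varepsilon\langle\lambda_2\rangle}.
\]
Finally, $|s_N(\bl)|\lesssim\prod_ie^{\pi(N-1)|y_i|}$. Collecting these bounds with $\varepsilon=1/N$, we get
\begin{equation}\label{Obound}
|\Omega_{\ba}(\bl)|\lesssim\prod_i\langle\lambda_i\rangle^{-(N+1)x_i}\,e^{(\pi(N-3)/2+1)|y_i|}\qquad\text{on }\mathcal R^N .
\end{equation}
In particular, $\Omega_{\ba}$ is integrable on $\mathcal H^N$.

For fixed $b$, or fixed large $M$, the integrands in \eqref{limb} and \eqref{limM} contain $N$ further Gamma factors in each variable. By \eqref{stirling} and \eqref{Obound}, they are
\[
\lesssim\prod_i\langle\lambda_i\rangle^{-x_i}e^{-(3\pi/2-1)|y_i|}\qquad\text{on }\mathcal R^N .
\]
We may thus deform the contours to $\mathcal H$, one variable at a time.

It remains to show that, on $\mathcal H$, each factor in large parentheses is at most $C(1+x)^{1+x}$, uniformly in large $b$ or $M$. Dominated convergence then applies, by \eqref{Obound}.

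For \eqref{limM}, put $M'=\alpha_j+M-\delta\le M$. The factor is at most
\[
C\,\frac{\Gamma(M'+x)}{\Gamma(M')M^x}\le C\Big(\frac{M'+x}M\Big)^x\le C(1+x)^x .
\]
For \eqref{limb}, the bound on the vertical part of $\mathcal H$ follows from $|\Gamma(b+\lambda)|\le\Gamma(b+\delta)$. On the horizontal parts, put $l=\lceil x\rceil$. For $0\le k<l$ we have $|b+\lambda+k|\ge\max(1,b-x)\ge b/(1+x)$. Therefore
\[
\Big|b^{\alpha_i-\lambda}\frac{\Gamma(b+\lambda)}{\Gamma(b+\alpha_i)}\Big|\le b^{\alpha_i-\delta+x}\,\frac{\Gamma(b+\delta-x+l)}{\Gamma(b+\alpha_i)}\Big(\frac{1+x}b\Big)^{l}\le C(1+x)^{l}.\qedhere
\]
\end{proof}

\end{document}
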